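# Dynamic Optimality Fails for B-trees, Even with Randomization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study online search in the B-tree model of Demaine, Iacono, Koumoutsos and Langerman, in which a tree with $N$ keys and fan-out at most $B$ is adjusted by splits, joins and rotations. We prove that every randomized online algorithm has competitive ratio $\Omega(\min\{\log_B N,\log\log B\})$ against an oblivious adversary. Thus no B-tree is dynamically optimal, and none is $o(\log\log N)$-competitive for all $B$. For $B\ge N^{1/\log\log N}$ the bound is tight: the optimal ratio is $\Theta(\log_B N)$, and a static tree attains it. For deterministic algorithms the same method gives $\Omega(\min\{\log_B N,\sqrt{\log B/\log\log B}\})$, which reaches $(\log N)^{1/3-o(1)}$. Hence no deterministic algorithm extends the $O(\log\log N)$ guarantee of Belga B-trees to all block sizes.

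## 1 Introduction

A search tree that can change its shape serves many sequences far faster than its worst case suggests. Competitive analysis asks how much of this gain is available without knowing the future. An online algorithm whose cost is always within a constant factor of the best offline cost is called *dynamically optimal* [ST85]. For binary search trees (BSTs), it is open whether such an algorithm exists. Tango trees are $O(\log\log N)$-competitive [DHIP07], and recent work proves the same ratio for Greedy [Lew26] and nearly the same for splay trees [CHH+26]. No superconstant lower bound is known.

**Dynamic optimality in external memory.** When data is transferred in blocks of size $B$ [AV88], the standard search tree is the B-tree [BM72]. Dynamic optimality is achievable if the offline tree is restricted. Bose, Douïeb and Langerman [BDL08] achieved it for B-trees that keep all leaves at one depth, and Iacono and Pareek [IP26] achieved it for weight-balanced BSTs. Bender, Farach-Colton and Kuszmaul [BFK22] gave buffered trees that compete with an adversary whose restructuring is limited.

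Demaine, Iacono, Koumoutsos and Langerman [DIKL19] defined the unrestricted B-tree model, which has rotations and equals the BST model when $B=2$. Their Belga B-tree is $O(\log\log N)$-competitive for $B=\log^{O(1)}N$, and they left larger $B$ as an open problem. For general $B$ their analysis gives the ratio $O(\log B+\log\log N)$. A static balanced tree has ratio $O(\log_B N)$, so $O(\sqrt{\log N})$ is always achievable.

**Our Contribution.** We show that dynamic optimality is impossible in this model. Our main result (§6) is that every online algorithm, randomized or not, has competitive ratio
$$\Omega(\min\{\log_B N,\ \log\log B\}).$$
This is $\Omega(\log\log N)$ for a wide range of block sizes. It also determines the optimal ratio for $B\ge N^{1/\log\log N}$. In that range self-adjustment improves on the ratio of a static tree by only a constant factor.

For deterministic algorithms we raise the second term to $\sqrt{\log B/\log\log B}$ (§7). This answers the open problem of [DIKL19] negatively for such algorithms. We do not settle whether a randomized algorithm can be $O(\log\log N)$-competitive for all $B$; our bound shows that this ratio would be the best possible.

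Both proofs use search sequences built from many nested copies of a small problem. The main tool is an entropy argument that bounds the cost of an arbitrary B-tree from below by the sum of local covering costs (§3). We then show how an offline tree combines local solutions (§4), and describe the local problem (§5).

Several ingredients come from earlier work. Our nested sequences generalize bit reversal [Wil89], and composition of sequences was used to amplify BST bounds in [JLWY24]. We view executions in the key–time plane, as in [DHIKP09]. The offline advantage in §6 comes from choosing among geometrically increasing durations, as in Meyerson's parking permit problem [Mey05]. In §7 the adversary attacks the algorithm's current state, as for metrical task systems [BLS92], and the offline tree uses a random offset, as in the static transformation of [DIKL19].

## 2 The B-tree model of computation

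We use the model of [DIKL19]. The keys are $1,\dots,N$, where $N\ge B\ge4$. Each node holds between $1$ and $B-1$ keys in search-tree order, and leaves may have different depths. A search places a pointer at the root, at unit cost, and must bring it to the node holding the requested key. The following operations have unit cost:

- Move the pointer to a child or to the parent.
- *Split* a node at one of its keys, which moves to the parent.
- *Join* two adjacent siblings, which reverses a split.
- *Rotate* an edge, redistributing the keys of its endpoints so that the child holds a different contiguous run of them.

The initial tree is a classic balanced B-tree. We write $\mathrm{OPT}(X)$ for the optimal offline cost of $X=x_0,\dots,x_{m-1}$. An online algorithm is *$\rho$-competitive* if its expected cost on every fixed $X$ is at most $\rho\cdot\mathrm{OPT}(X)+a$, where $a$ depends only on $N$ and $B$. Logarithms are binary, and $H$ denotes entropy.

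**Ranges and depths.** Let $T_t$ be the tree just before the search for $x_t$. The *range* of a node is the interval of keys in its subtree. The *depth* $d_t(y)$ of a key $y$ is the number of nodes of $T_t$ whose range contains $y$. We use only three facts about the online tree.

- **(F1)** The search for $x_t$ costs at least $d_t(x_t)/2$. Indeed, an operation raises any key by at most one level and lowers the pointer by at most one level.
- **(F2)** An operation creates at most two new ranges.
- **(F3)** Every random key $y$ satisfies $H(y)\le\log(2B)\cdot\mathbb E\,d_t(y)$ for a fixed tree $T_t$. Indeed, fewer than $B^i$ keys have depth $i$, so $\sum_y(2B)^{-d_t(y)}\le1$, and Gibbs' inequality applies.

**Auxiliary trees.** Our offline tree is partitioned into classic balanced B-trees, called *auxiliary trees*.

**Lemma 2.1 ([DIKL19, §4]).** *Each of the following costs $O(1+\log_B k)$, where $k$ is the number of keys in the auxiliary trees involved:*

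1. *Search an auxiliary tree.*
2. *Cut its keys in a given interval into a new auxiliary tree, which becomes its child.*
3. *Merge a child auxiliary tree into its parent.*

In [DIKL19] the interval comes from a preferred path. The implementation, by splitting and concatenation, uses only the fact that it is an interval.

## 3 Lower bounds: from B-trees to screens

In this section we reduce the cost of any B-tree on a product sequence to a sum of local quantities.

**Product sequences.** Fix $Q$ and $K$ with $10\le Q\le B$ and $Q^K\le N$. Identify the first $Q^K$ keys, in order, with the strings of $K$ digits from $\{0,\dots,Q-1\}$. A *box of depth $g$* is the set of keys with a given prefix of length $g$. If $g<K$, it has $Q$ *children*, numbered by the next digit.

*Step $s$* of a box of depth $g$ is the time interval $[sQ^g,(s+1)Q^g)$. We write $s_g(t)=\lfloor t/Q^g\rfloor$. Steps $rQ,\dots,(r+1)Q-1$ form *round $r$*, so a round of a box is one step of each of its children.

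Every box $I$ of depth less than $K$ has a *stream* $\sigma_I$. It *requests* one child $\sigma_I(s)$ in each step $s$, and it requests every child exactly once in each round. To obtain $x_t$, start at the box of depth $0$ and repeatedly move from the current box $I$, of depth $g$, to its child $\sigma_I(s_g(t))$.

By induction on the depth, **every box is searched exactly once in each of its steps**. The length $m$ is a multiple of $Q^K$. At each depth there are then $m$ pairs consisting of a box and one of its steps.

**Screens.** Fix an execution of cost $C$. A *rectangle* is a range $J$ together with a maximal time interval $[t_1,t_2]\subseteq[0,m)$ during which $J$ is a range of $T_t$. Discard from $J$ the keys beyond the first $Q^K$, and ignore the rectangle if none remain.

Let $g$ be the least integer such that $J$ contains a whole box of depth $g+1$. Then $J$ meets at most two boxes of depth $g$. For each such box $I$, the rectangle creates a *screen* of $I$. This is the interval of children of $I$ that meet $J$, and it is *active* in the steps of $I$ that overlap $[t_1,t_2]$. Screens of different rectangles are considered distinct. The screens active in a step are determined by the trees $T_t$ up to the end of that step.

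An active screen is *hit* if it contains the requested child. Its *price* is one plus its number of hits. Let $S$ be the total price of all screens. Let $U_{I,s}$ be the union of the screens of $I$ active in step $s$, and define the *covered volume*
$$V=\sum_{I,s}\frac{|U_{I,s}|}{Q},$$
where $I$ ranges over the boxes of depth less than $K$. Thus $0\le V\le Km$.

**Lemma 3.1.** $S=O(C+N)$.

*Proof.* Consider a rectangle, with $g$ as above, and let $a$ be the number of $t\in[t_1,t_2]$ with $x_t\in J$. Suppose that $[t_1,t_2]$ overlaps $b$ steps of depth $g+1$. A box of depth $g+1$ inside $J$ is searched at least $b-2$ times during $[t_1,t_2]$, so $b\le a+2$.

At most two boxes of depth $g+1$ meet $J$ without lying inside it, and each is searched at most $b$ times. Hence at most $3a+4$ searches during $[t_1,t_2]$ fall in the children covered by the rectangle's screens. These account for all hits, except possibly those in the first and last step of each screen. The total price of the rectangle's screens is therefore at most $3a+10$.

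Summed over all rectangles, $a$ gives $\sum_t d_t(x_t)\le2C$ by (F1). By (F2) there are at most $N+2C$ rectangles. ∎

The next lemma says that leaving children uncovered also has a cost.

**Lemma 3.2.** $S\log(2B)\ \ge\ \big(Km(1-1/Q)-2V\big)\log Q$.

*Proof.* We construct random keys $y_t$ with large entropy and small depth, and apply (F3).

Call two distinct steps $s,s'$ in the same round of $I$ *compatible* if $\sigma_I(s')\notin U_{I,s}$ and $\sigma_I(s)\notin U_{I,s'}$. Let $\mu_{I,s}$ be the distribution that gives probability $1/Q$ to $\sigma_I(s')$ for each $s'$ compatible with $s$, and the remaining probability to $\sigma_I(s)$. Compatibility is symmetric, and each round is a permutation. Hence, for every child $c$ and every round,
$$\sum_{s\text{ in the round}}\mu_{I,s}(c)=1.$$

Generate $y_t$ in the same way as $x_t$, except that at a box $I$ of depth $g$ the child is drawn from $\mu_{I,s_g(t)}$. Since a step of a child is a round of its parent, induction on the depth gives, for every box $I$ and step $s$,
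$$\sum_{t\in\text{step }s}\Pr[y_t\in I]=1. \tag{1}$$

By the chain rule and (1), $\sum_tH(y_t)=\sum_{I,s}H(\mu_{I,s})$. Each step compatible with $s$ contributes $(\log Q)/Q$ to $H(\mu_{I,s})$. A round has at least $Q(Q-1)-2\sum_s|U_{I,s}|$ ordered compatible pairs. Therefore
$$\sum_tH(y_t)\ge\big(Km(1-1/Q)-2V\big)\log Q.$$

Each node of $T_t$ whose range contains $y_t$ gives a distinct active screen containing one of the children chosen by $y_t$. But $\mu_{I,s}$ chooses a covered child only when that child is $\sigma_I(s)$. By (1), $\sum_t\mathbb E\,d_t(y_t)$ is thus at most the total number of hits, which is at most $S$. Now (F3) proves the lemma. ∎

**Corollary 3.3.** *Let the streams and the execution be random, and let $\gamma\ge\log B/\log Q$. If $\mathbb EV\le Km/5+\gamma\,\mathbb ES$, then $\mathbb EC=\Omega(Km/\gamma)-O(N)$.*

*Proof.* Lemma 3.2 gives $4\gamma\,\mathbb ES\ge Km(1-1/Q-2/5)\ge Km/2$. Apply Lemma 3.1. ∎

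## 4 Upper bounds: transforming local plans into a B-tree

A *layout* of a box is a family of intervals of its children with three properties:

- Any two intervals are nested or disjoint.
- No two disjoint intervals are adjacent.
- No interval contains child $0$ or child $Q-1$.

A child is *exposed* if it lies in no interval. To *open* an outermost interval is to delete it, and *closing* is the reverse operation. The *distance* between two layouts is the least number of these operations that turns one into the other. A *plan* assigns to every step of a box a layout in which the requested child is exposed.

Suppose that every box of depth less than $K$ has a plan. Let $\delta_g(t)$ be the distance between the layouts in steps $s_g(t)$ and $s_g(t)+1$ of the depth-$g$ box containing $x_t$. Let $e_g(t)$ be such that every box of depth $g$ exposes at most $2^{e_g(t)}$ children in each of these two steps.

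**Lemma 4.1.** *Up to an additive term depending only on $N$ and $B$,*
$$\mathrm{OPT}(X)=O\Bigg(\sum_t\bigg[1+\frac{\sum_he_h(t)}{\log B}+\sum_g\delta_g(t)\Big(1+\frac{\sum_{h\ne g}e_h(t)}{\log B}\Big)\bigg]\Bigg).$$

*Proof.* Regard the intervals of all current layouts as intervals of keys. Add one interval for the keys beyond the first $Q^K$, if there are any. These intervals are nested or disjoint. No two disjoint ones are adjacent, because layouts avoid the extreme children of their boxes.

Give each interval an auxiliary tree, holding the keys for which it is the innermost interval. Put the keys in no interval in the *top* auxiliary tree. This defines a valid B-tree, and the cost of building it initially is bounded in terms of $N$ and $B$.

We maintain the invariant that each box has the layout of the step in which it will next be searched. At time $t$, the key $x_t$ is then in the top auxiliary tree. Every box of depth $h$ has its layout for step $s_h(t)$ or $s_h(t)+1$, so the top tree has at most $2^{\sum_he_h(t)}$ keys. This bounds the cost of the search.

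After the search, update the layouts of the $K$ boxes containing $x_t$, deepest first. While the box of depth $g$ is updated, it is still exposed in all its ancestors. Opening or closing one of its intervals is therefore a merge or a cut of the top tree. Throughout this update the top tree has at most $2Q\cdot2^{\sum_{h\ne g}e_h(t)}$ keys. Since $Q\le B$, Lemma 2.1 gives the stated bound. ∎

## 5 Streams of sweeps and probes

Both lower bounds use streams of the following form. Let $Q=2^f$, where $f$ is a sufficiently large power of two. A *cell of level $j$*, for $0\le j\le f-4$, is an aligned interval of $Q/2^j$ children.

A child is *reserved* if its number is a multiple of $16$, and *regular* otherwise. Within a round, a child is *fresh* until it is requested. A cell is *empty* if it has no fresh reserved child.

A round starts with a *main phase*, each of whose steps is of one of two kinds:

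- A *sweep* requests the leftmost fresh regular child.
- A *probe* of a nonempty cell requests its leftmost fresh reserved child.

The round ends with a *cleanup*, which requests the remaining children from left to right.

**High-level overview.** By Lemma 3.2, a cheap tree must keep a constant fraction of the children covered. It can use a few long screens or many short ones. Probes penalize each choice, since they force a screen either to be hit or to be discarded. The offline tree knows which scale will be disturbed least.

**Cores of screens.** A screen is *short* if it contains no cell, in which case it has fewer than $32$ children. Otherwise its *core* is the leftmost largest cell that it contains. A screen with core $c$ has length less than $4|c|$. It therefore lies in the interval $\hat c$ of length $7|c|$ centered on $c$.

**Lemma 5.1.** *Short screens contribute at most $64S$ to $V$. After $P$ probes in the main phase of a round, screens with empty cores cover at most $112P$ children.*

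*Proof.* A screen is hit in every round throughout which it is active. A screen with $h$ hits is thus active in at most $(h+2)Q$ steps. If it is short, it contributes at most $32(h+2)$ to $V$.

The maximal empty cells are disjoint and have total size at most $16P$. A screen with an empty core lies in $\hat c$ for one of these cells $c$. ∎

**Cursors.** The *cursor* of a cell is its leftmost fresh reserved child, or its last child if it is empty. The *sweep cursor* is the leftmost fresh regular child during the main phase, staying in place if none remains. During the cleanup it is the leftmost fresh child.

Partition the children into aligned *chunks* of size $z=f^4$. Let $E_j$ be the union of the chunks that contain child $0$, child $Q-1$, the sweep cursor, or the cursor of a cell of level at most $j$. The *gaps* of $E_j$ are the maximal intervals of its complement. They form a layout with $O(2^j)$ intervals and $O(2^jz)$ exposed children.

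A cursor *jumps* when it moves to another chunk. Within a round, the cursors of one level move rightward through disjoint cells, and the sweep cursor moves left at most once. Hence a round has
$$O(fQ/z)=O(Q/f^3)\quad\text{jumps}. \tag{2}$$

## 6 A lower bound for randomized B-trees

**Theorem 6.1.** *Every randomized online B-tree algorithm has competitive ratio $\Omega(\min\{\log_BN,\log\log B\})$.*

We may assume that $B$ exceeds any fixed constant. Let $f$ be the largest power of two with $f^3\le\log B$. Let $\tau=f^2$, and let $\lambda$ be the largest power of two with $\lambda\le(\log f)/8$. Then $\lambda=\Theta(\log\log B)$ and $\log B/\log Q<8\tau$.

**The random stream.** The main phase consists of $n=15Q/(16\tau)$ *ticks*. A tick begins with $\tau$ sweeps. Then, for each level $j$ in turn, with probability $2^{-j}$ it performs a *burst of level $j$*, which probes every nonempty cell of that level once. All coin tosses are independent.

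All boxes of the same depth use the same stream, and different depths use independent streams. Each level contributes at most one probe per tick in expectation. The number $P$ of probes in a round therefore satisfies
$$\mathbb EP\le nf\le Q/f. \tag{3}$$

**Lemma 6.2.** *For every online algorithm, $\mathbb EV\le Km/5+O(\tau)\,\mathbb ES$.*

*Proof.* Exactly $1/16$ of the steps are not sweeps, and they contribute at most $Km/16$ to $V$. Short screens contribute $O(S)$ by Lemma 5.1. It remains to consider a screen with a core that is active during some sweep of a tick. There are three cases.

1. *The screen is not active at the tick's last sweep.* Then it ends in this tick, which happens once per screen. These cases contribute at most $\tau S$.

2. *It is active at the last sweep, and its core is then empty.* By Lemma 5.1, all such screens together contribute at most $112P$ over the round. By (3), the expected total is at most $112Km/f\le Km/10$.

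3. *It is active at the last sweep, and its core, of level $j$, is then nonempty.* It contributes at most $4\tau2^{-j}$ during the sweeps of this tick.

The screens in case 3 are determined before the tick's coins affect any search. Indeed, up to the end of step $s$ of a box, the searches depend on its stream only through steps $0,\dots,s$, and the other depths are independent. So, conditioned on a screen being in case 3, the tick has a burst of level $j$ with probability $2^{-j}$.

If it does, some child of the core is requested after the last sweep of the tick: either this burst probes the core, or an earlier burst of the tick has emptied it. The screen is then hit in this tick or ends in it. There are at most $S$ such events in total. Thus the sum of $2^{-j}$ over all occurrences of case 3 has expectation at most $\mathbb ES$, and this case contributes at most $4\tau\,\mathbb ES$. ∎

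**Lemma 6.3.** *There is a plan, whose layouts in each round depend only on that round's coins, such that on average over the steps of a round:*

- *the expected distance to the next layout is $O(1/(\lambda\tau))$;*
- *the expected logarithm of the number of exposed children is $O(\sqrt f\log f)$.*

*Proof.* Let $d=\log f$ and $F=\lfloor\sqrt f\rfloor$. The *candidate* levels are $d,2d,\dots,Fd$. For each candidate $j$, partition the ticks of the round into consecutive *periods* of $\lambda2^j$ ticks. These lengths divide $n$, and the periods of different candidates are nested.

A period of candidate $j$ is *quiet* if it has no burst of a level in $(j,j+d]$. Since $1-x\ge4^{-x}$ for $0\le x\le1/2$, a period is quiet with probability at least
$$4^{-\lambda2^j\sum_{i>j}2^{-i}}=4^{-\lambda}\ge f^{-1/4}.$$
These events are independent for different candidates, since they concern disjoint sets of levels.

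The *state* of a tick is the largest candidate whose period containing the tick is quiet. If there is none, the state is $0$. The cleanup also has state $0$. By nesting, a state $j>0$ is held for whole periods of candidate $j$.

In state $j$ we use the gaps of $E_j$ as the layout. The exception is a burst of level greater than $j$, during which we use the empty layout. The requested child is always exposed. Layout changes have four causes.

1. *Jumps.* Each changes $O(1)$ gaps. By (2), they cost $O(Q/f^3)$ per round.

2. *Changes of state.* Entering and leaving a period in state $j>0$ costs $O(2^j)$, and the period lasts $\lambda2^j$ ticks. The total per round is $O(n/\lambda)$. Resetting the cursors between rounds, in state $0$, adds $O(1)$.

3. *Bursts of level greater than the state $j>0$.* Each costs $O(2^j)$, to open all gaps and close them again. Since the period is quiet, the burst has level greater than $j+d$. The expected cost per tick is at most
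$$\sum_{\text{candidates }j}\ \sum_{i>j+d}O(2^j)\,2^{-i}=O(F2^{-d})=O(f^{-1/2}).$$

4. *Bursts in state $0$.* These cost $O(f)$ per tick. A tick has state $0$ with probability at most $(1-f^{-1/4})^F=e^{-\Omega(f^{1/4})}$.

The expected total per round is $O(n/\lambda)=O(Q/(\lambda\tau))$.

Outside bursts, at most $O(2^{Fd}z)$ children are exposed, and the logarithm of this number is $O(\sqrt f\log f)$. During bursts the logarithm is at most $f$. By (3), bursts occupy an expected fraction of at most $1/f$ of the steps. ∎

We now combine the two lemmas.

*Proof of Theorem 6.1.* Let $R=\min\{\log_BN,\lambda\}$ and $K=\lfloor R\tau\rfloor$. Then $Q^K\le2^{Rf^3}\le B^R\le N$. By Lemma 6.2 and Corollary 3.3, every online algorithm has expected cost
$$\Omega(Km/\tau)-O(N)=\Omega(Rm)-O(N).$$

For the offline cost, give all boxes of one depth the plan of Lemma 6.3 for their common stream. Let $e_g(t)$ be the sum of the logarithms of the numbers of children exposed in steps $s_g(t)$ and $s_g(t)+1$.

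Choose $t$ uniformly from $[0,m)$. The values $s_g(t)\bmod Q$ are the base-$Q$ digits of $t$, so they are independent and uniform. The rounds of each stream are independent and identically distributed, so the distribution of $(\delta_g(t),e_g(t))$ given $t$ depends only on the corresponding digit. Since the streams are also independent, these pairs are independent for different $g$.

Lemmas 4.1 and 6.3 now give, up to an additive term depending only on $N$ and $B$,
$$\mathbb E\,\mathrm{OPT}(X)=O(m)\Big(1+\frac K{\lambda\tau}\Big)\Big(1+\frac{K\sqrt f\log f}{\log B}\Big)=O(m).$$
The last equality uses $K\le\lambda f^2$ and $\log B\ge f^3$.

Take expectations over $X$ in the definition of $\rho$-competitiveness and let $m\to\infty$. This gives $\rho=\Omega(R)$. ∎

**Corollary 6.4.** *For $N^{1/\log\log N}\le B\le N$, the optimal randomized competitive ratio is $\Theta(\log_BN)$. For fixed $\varepsilon>0$ and $2^{(\log N)^\varepsilon}\le B\le N^{1/\log\log N}$, it is $\Omega(\log\log N)$.*

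*Proof.* In both ranges $\log\log B=\Omega(\log\log N)$, so Theorem 6.1 gives the lower bounds. The static initial tree is $O(\log_BN)$-competitive because $\mathrm{OPT}(X)\ge m$. ∎

## 7 A stronger bound for deterministic B-trees

Against a deterministic algorithm, each box can aim its probes at the screens that the algorithm actually holds.

**Theorem 7.1.** *Every deterministic online B-tree algorithm has competitive ratio $\Omega(\min\{\log_BN,\sqrt{\log B/\log\log B}\})$.*

Again we may assume that $B$ is large. Let $f$ now be the largest power of two with $f\le\log B$, and put
$$w=f^2,\qquad k=3\log f+10,\qquad \Delta=\big\lceil\sqrt{f\log f}\,\big\rceil.$$

**The adaptive stream.** Each box has its own stream. At the start of its step $s$, the adversary knows the screens that were active in step $s-1$. Call such a screen *live* if it has a core that is currently nonempty. In the main phase, unless a burst is in progress, the adversary applies the first possible rule:

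1. If a live screen has a core of level less than $k$, probe that core.
2. If, for some $j\ge k$, a cell of level $j-k$ contains $w$ distinct level-$j$ cores of live screens, probe these cores in the next $w$ steps. We call this a *burst of level $j$*.
3. Sweep.

The main phase ends when no fresh regular child remains. It also ends, *early*, once at least $Q/10^4$ probes have been made in the round and no burst is in progress.

**Lemma 7.2.** $V\le Km/5+O(S)$.

*Proof.* Each probe is aimed at a screen, which is hit by the probe or has already ended. A burst aims at distinct screens, and a screen found to have ended is never targeted again. The total number of probes is thus at most $S$. Rounds that end early therefore contribute at most $10^4S$ to $V$.

In the other rounds, the steps that are not sweeps contribute at most $Km/16$. Short screens, and screens in their first active step, contribute $O(S)$.

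Consider the remaining screens at a sweep. By Lemma 5.1, those with empty cores cover at most $112Q/10^4$ children. The others are live, and rules 1 and 2 did not apply. So they have no cores of level less than $k$, and fewer than $w2^{j-k}$ distinct cores of each level $j\ge k$. They cover at most $7fwQ/2^k\le Q/100$ children. The three fractions $1/16$, $112/10^4$ and $1/100$ sum to less than $1/5$. ∎

**Lemma 7.3.** *There is a randomized plan that always exposes $2^{O(\Delta)}$ children and whose expected total distance per round is $O(Qk/\Delta)$.*

*Proof.* Choose $a\in\{0,\dots,\Delta-1\}$ uniformly, independently of the stream. The *cut levels* are the levels $k+a+i\Delta\le f-4$ for integers $i\ge0$. The *base layout* consists of the gaps of $E_i$ for all cut levels $i$. It is a layout because the sets $E_i$ increase with $i$.

The base layout exposes $E_{k+a}$, which serves all sweeps, the cleanup, and the probes of rule 1. Before a burst, we open every interval containing a child requested in that burst. We keep this layout throughout the burst. Afterwards we close those intervals and update the base layout.

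*Maintaining the base layout.* A jump changes the sets $E_i$ only on two chunks. It suffices to open the intervals that meet or adjoin these chunks and to close their replacements. There are $O(1)$ such intervals per cut level. By (2), jumps cost $O(Q/f^2)$ per round. A base layout has $O(Q/z)$ intervals, so rebuilding it between rounds costs $O(Q/z)$.

*Bursts.* Consider a burst of level $j$ inside a cell $v$ of level $j-k$. We count the opened gaps of $E_i$ for each cut level $i$.

- If $i\ge j$, there are none, because the requested children are cursors of level-$j$ cells.
- If $i\le j-k$, then $v$ lies in a single cell of each level up to $i$. It meets $O(f)$ chunks of $E_i$, and hence $O(f)$ gaps. Over all these cut levels the count is $O(f^2/\Delta)=O(w/\Delta)$.
- If $j-k<i<j$, there are at most $w$. The expected number of cut levels in this range is at most $k/\Delta$.

A burst lasts $w$ steps and thus has expected cost $O(wk/\Delta)$. This proves the bound on distance.

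*Exposure.* The base layout exposes $O(2^{k+\Delta}z)$ children, and a burst opens at most $wf$ intervals. Consider an opened interval, and let $i$ be the largest cut level at which it is a gap. It contains no whole cell of level $i$, so it lies within two adjacent cells of that level.

If $i$ is the last cut level, its length is $O(2^\Delta)$. Otherwise, opening it exposes only its children in $E_{i+\Delta}$. These lie in the chunks of $O(2^\Delta)$ cursors. In total, $2^{\Delta+O(\log f)}=2^{O(\Delta)}$ children are exposed. ∎

*Proof of Theorem 7.1.* Let $K=\lfloor\min\{\log_BN,f/\Delta\}\rfloor$, so that $Q^K\le N$. By Lemma 7.2 and Corollary 3.3, the online cost is $\Omega(Km)-O(N)$.

With the plans of Lemma 7.3, we have $\sum_ge_g(t)=O(K\Delta)=O(\log B)$ at all times. By Lemma 4.1, their expected cost, up to a fixed additive term, is
$$O\big(m(1+Kk/\Delta)\big)=O\big(m(1+fk/\Delta^2)\big)=O(m).$$
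Hence $\mathrm{OPT}(X)=O(m)$ up to that term. Letting $m\to\infty$ gives the ratio $\Omega(K)$. ∎

**Corollary 7.4.** *If $(\log N)^{2/3}(\log\log N)^{1/3}\le\log B\le\log N$, the optimal deterministic competitive ratio is $\Theta(\log_BN)$. At the lower end of this range it is $\Theta((\log N/\log\log N)^{1/3})$.*

*Proof.* In this range $\log_BN=O(\sqrt{\log B/\log\log B})$, so Theorem 7.1 matches the ratio of the static tree. ∎

The online node size enters both proofs only through (F3). Theorems 6.1 and 7.1 therefore remain true when the online tree may use nodes of size $B^c$, for any constant $c$.

## 8 Open Problems

The first question is whether some randomized B-tree is $O(\log\log N)$-competitive for every $B$. Such a structure would be optimal in the second range of Corollary 6.4, and by Corollary 7.4 it would need its randomness.

For deterministic algorithms, the optimal ratio at the worst block size lies between $(\log N)^{1/3-o(1)}$ and $O(\sqrt{\log N})$. What is the correct exponent?

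Gaps also remain for small blocks. For $B=\log^{\Theta(1)}N$, Belga B-trees have ratio $O(\log\log N)$, while our lower bounds are $\Omega(\log\log\log N)$ with randomization and $(\log\log N)^{1/2-o(1)}$ without it. For constant $B$ our bounds are trivial, so dynamic optimality for BSTs remains open.
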